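\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\title[Simple Noetherian rings of finite global dimension]{Morita
equivalence for simple Noetherian rings of finite global dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In this paper we show that a simple Noetherian ring of finite
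global dimension is Morita equivalent to a domain, provided that
its center is infinite. This answers, in particular for all rings
of characteristic zero, a question left open by work of Faith,
Michler and Stafford in the 1970s. We also classify the finitely
generated projective modules of rank at least two over such a
ring. No assumption on Krull dimension is made. In the proof,
the obstruction to projectivity is placed
in a family, its $\Ext$ groups are bounded by those of an
associated graded module, as in work of Boyarchenko, and the parameter is then chosen so that
the obstruction vanishes.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}

\tableofcontents


\section{Introduction}\label{s:intro}

\subsection{}\label{ss:question}
Let $R$ be a simple Noetherian ring. By Goldie's theorem, its
classical ring of quotients $\operatorname{Frac}(R)$ is a matrix
ring over a division ring. The {\em rank} of a finitely generated
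right $R$-module $M$ is
\[
\rho(M)=\operatorname{length}\bigl(M\otimes_R\operatorname{Frac}(R)\bigr).
\]
Thus $R$ is a domain exactly when $\rho(R)=1$. The natural
extension of the Wedderburn--Artin theorem to this setting would
say that $R$ is Morita equivalent to a domain. This holds if and
only if $R$ has a projective module of rank $1$; see \cite{HR}.

\subsection{}\label{ss:history}
Such a module need not exist. Zalesskii and Neroslavskii \cite{ZN}
constructed a simple Noetherian ring with zero divisors and no
nontrivial idempotents, and Stafford \cite{St-ex} showed that it
is not Morita equivalent to a domain. That ring has infinite
global dimension, so the following question remained.

\medbreak

\noindent
{\em Is every simple Noetherian ring of finite global dimension
Morita equivalent to a domain?}

\medbreak

The answer is positive when the global dimension is at most $2$,
by a theorem of Faith and Michler (see \cite{CF}), and when the
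Krull dimension is $1$, by a theorem of Stafford \cite{St-mor}. To
our knowledge these are the only general cases that have been
settled. The splitting theorems of \cite{St-stable} apply in
higher dimensions, but they require an excess of rank that grows
with the Krull dimension, and so they do not reach rank $1$.

\subsection{}\label{ss:results}
Assume that $R$ has finite global dimension and that its center,
which is a field, is infinite. The second condition is automatic
in characteristic zero. We show that
\begin{enumerate}[(1)]
\item $R$ is Morita equivalent to a domain;
\item if $P,Q$ are finitely generated projective modules with
$\rho(P)>\rho(Q)$, then $Q$ is a direct summand of $P$; and
\item every class of positive rank in $K_0(R)$ is represented by a
projective module, which is unique when the rank is at least $2$.
\end{enumerate}
These assertions form Theorem \ref{t:main}. It is stated, together
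with its consequences for the structure of $R$, in Section
\ref{s:projective}, and the proof is finished in Section
\ref{s:proof}.

\subsection{}\label{ss:method}
We bound $\Ext$ modules as in Boyarchenko's paper \cite{Bo} on
quantizations of Kleinian singularities. There, certain bimodules
of rank $1$ depending on a parameter are shown to be projective,
and hence to give Morita equivalences. Since the rings have finite
global dimension, the obstruction consists of finitely many $\Ext$
modules. These are bounded by the $\Ext$ modules of an associated
graded module, which does not depend on the parameter. The
parameter is then moved to a value at which no nonzero module
satisfies the bound.

\medbreak

An arbitrary simple ring comes with neither a filtration nor a
parameter, so we supply both. We look for a surjection $P\to Q$
with $\rho(P)=\rho(Q)+1$; the obstruction is a cokernel. We
replace a homomorphism $h$ by a pencil $h+tf$ and filter its
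cokernel by the degree in $t$. The associated graded module is
controlled by $f$ and by the restriction of $h$ to $\Ker f$. This
gives a bound on the $\Ext$ modules of the cokernel which, for
well chosen $f$ and $h$, raises its homological codimension by one
(Sections \ref{s:grade} and \ref{s:pencils}). By repeating this
step we push the codimension beyond the global dimension of $R$,
and then we give the parameters values in the center (Section
\ref{s:torsion}).

\subsection{}\label{ss:finite}
The question of \S\ref{ss:history} is {\em not} answered here for
rings whose center is a finite field. The size of the center
matters only in the last step just described, where finitely many
values of each parameter must be avoided. We do not know whether
the hypothesis can be removed.

\subsection{}\label{ss:related}
Several other ingredients are classical. The way simplicity enters
Section \ref{s:torsion} goes back to the proof by Eisenbud and
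Robson \cite{ER} that modules of finite length over a simple
non-Artinian ring are cyclic, and to its development in
\cite{St-stable}. Adding a general multiple of one generator to
another is the basic move in the commutative theory of \cite{Ba}
and \cite{EE}, and our deduction of cancellation follows
\cite{Ba}. For Weyl algebras, splitting and cancellation in rank
at least $2$ are due to Stafford \cite{St-weyl}. His conjecture
that torsion modules over Weyl algebras are cyclic is the subject
of the recent preprint \cite{AMP}, which we do not use.

\subsection{}\label{ss:notation}
Our conventions are as follows. {\em Noetherian} means left and
right Noetherian, and {\em regular} means of finite global
dimension. Modules are finitely generated right modules, except
that $\Ext^i_A(M,A)$ is a left $A$-module. We put
$M^*=\Hom_A(M,A)$.

\medbreak

Let $A$ be a Noetherian algebra over a field $F$, and $M$ an
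$A$-module. We write $M[t]=M\otimes_F F[t]$. A field extension
$L/F$ is {\em rational} if $L=F(t_1,\dotsc,t_r)$ with the $t_i$
algebraically independent and $r\geq0$. We then write
$A_L=A\otimes_F L$ and $M_L=M\otimes_F L$. The ring $A_L$ is a
localization of a polynomial ring over $A$, so it is Noetherian.
If $A$ is simple with center $F$, then $A_L$ is simple with center
$L$.

\medbreak

We use the following facts about modules over a simple Noetherian
ring; see \cite[Chapters 2 and 3]{MR}. Rank is additive on exact
sequences, and a module is torsion if and only if its rank is $0$.
A torsion-free module embeds in a free module, and it is uniform
if and only if its rank is $1$. Every module contains an essential
submodule which is a finite direct sum of uniform ones. The
quotient of a module by an essential submodule is torsion.


\section{A study of homological codimension}\label{s:grade}

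\subsection{}
Let $A$ be a Noetherian ring. The {\em grade} of an $A$-module $M$
is
\[
j_A(M)=\inf\bigl\{i \bigm| \Ext^i_A(M,A)\neq0\bigr\}.
\]
We do not assume the Auslander condition, so the grade may drop on
passing to a submodule. For this reason we work with the following
classes.

\begin{defin}
For $c\geq0$, let $\cT_c(A)$ be the class of $A$-modules $M$ such
that $j_A(N)\geq c$ for every subquotient $N$ of $M$.
\end{defin}

\begin{lem}\label{l:basic}
\begin{enumerate}[\rm(1)]
\item The class $\cT_c(A)$ contains $\cT_{c+1}(A)$ and is closed
under submodules, quotients and extensions.
\item If $A$ is simple, then $\cT_1(A)$ is the class of torsion
modules. Every homomorphism from a nonzero right ideal to such a
module has nonzero kernel.
\item If $A$ has global dimension $d<\infty$ and $j_A(M)>d$, then
$M=0$.
\end{enumerate}
\end{lem}

\begin{proof}
A subquotient of an extension is an extension of subquotients, so
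(1) follows from the long exact sequence of $\Ext$. A module over
a simple Noetherian ring is torsion if and only if $M^*=0$, and
subquotients of torsion modules are torsion. A nonzero right ideal
is not torsion. This gives (2).

For (3), suppose that $M\neq0$ has projective dimension $p\leq d$.
Then $\Ext^p_A(M,N)\neq0$ for some finitely generated $N$. The
functor $\Ext^p_A(M,-)$ is right exact and $N$ is a quotient of a
free module of finite rank, so $\Ext^p_A(M,A)\neq0$.
\end{proof}

\subsection{}
For the rest of this section $A$ is a Noetherian algebra over a
field $F$. We filter $A[t]$ by the degree in $t$. By a {\em good
filtration} of an $A[t]$-module $N$ we mean an exhaustive chain of
$A$-submodules $0=N_{-1}\subseteq N_0\subseteq N_1\subseteq\dotsb$
such that $N_it\subseteq N_{i+1}$ and $\gr N$ is finitely
generated over $A[t]$.

\medbreak

The next lemma is a case of \cite[Proposition 3.1]{Bj}, the result
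which bounds the $\Ext$ modules in \cite{Bo}.

\begin{lem}\label{l:bjork}
If $N$ has a good filtration, then $j_{A[t]}(N)\geq j_{A[t]}(\gr
N)$.
\end{lem}

\begin{proof}
Choose a resolution of $\gr N$ by graded free modules of finite
rank, and lift it to a filtered free resolution of $N$. Apply
$\Hom_{A[t]}(-,A[t])$. Each term of the resulting complex has an
exhaustive filtration that is bounded below, and the associated
graded complex computes $\Ext^\bullet_{A[t]}(\gr N,A[t])$. In
every degree where the latter complex is exact, so is the former.
\end{proof}

\subsection{}
The estimate below is the source of the gain in codimension.

\begin{prop}\label{p:gain}
Let $C$ be an $A[t]$-module, generated by a finitely generated
$A$-submodule $C_0$, and put $C_1=C_0+C_0t$. Suppose that
\[
C_0\in\cT_c(A) \qquad\text{and}\qquad C_1/C_0\in\cT_{c+1}(A).
\]
Then $C\otimes_{F[t]}F(t)$ belongs to $\cT_{c+1}(A_{F(t)})$.
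\end{prop}

\begin{proof}
Every subquotient of $C\otimes_{F[t]}F(t)$ is the localization of
an $A[t]$-subquotient $N$ of $C$, and $\Ext$ commutes with this
localization. So it suffices to show that $j_{A[t]}(N)\geq c+1$.

\medbreak

Filter $C$ by $C_i=C_0+C_0t+\dotsb+C_0t^i$. For $i\geq1$,
multiplication by $t^{i-1}$ maps $C_1/C_0$ onto $C_i/C_{i-1}$.
Give $N$ the induced filtration and put $G=\gr N$. This is a
graded subquotient of the finitely generated module $\gr C$. Hence
the filtration of $N$ is good, and
\begin{equation}\label{e:pieces}
G_0\in\cT_c(A),\qquad G_i\in\cT_{c+1}(A)\quad\text{for all }i\geq1.
\end{equation}
By Lemma \ref{l:bjork}, we only have to prove that
$j_{A[t]}(G)\geq c+1$.

\medbreak

The kernel and cokernel of $t:G\to G$ are finitely generated
graded modules killed by $t$, so they vanish in large degrees.
Thus there is $l\geq1$ such that $G_{\geq l}\cong G_l[t]$. By
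\eqref{e:pieces},
\[
\Ext^i_{A[t]}(G_l[t],A[t])\cong\Ext^i_A(G_l,A)[t]=0
\qquad\text{for } i\leq c.
\]
The quotient $G/G_{\geq l}$ has a finite filtration with factors
$G_0,\dotsc,G_{l-1}$, on which $t$ acts by zero. For each of these
factors $G_s$, Rees' change of rings isomorphism and
\eqref{e:pieces} give
\[
\Ext^i_{A[t]}(G_s,A[t])\cong\Ext^{i-1}_A(G_s,A)=0
\qquad\text{for } i\leq c.
\]
The long exact sequence of $\Ext$ now shows that $j_{A[t]}(G)\geq
c+1$.
\end{proof}

\begin{cor}\label{c:basechange}
If $M\in\cT_c(A)$ and $L/F$ is rational, then $M_L\in\cT_c(A_L)$.
\end{cor}

\begin{proof}
We may assume that $c\geq1$ and $L=F(t)$. Apply Proposition
\ref{p:gain} to $C=M[t]$ and $C_0=M$, with $c-1$ in place of $c$.
\end{proof}


\section{Pencils of homomorphisms}\label{s:pencils}

\subsection{}
In this section $A$ is again a Noetherian algebra over a field
$F$, and $K,M$ are $A$-modules. We first consider the generic
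member of a pencil of homomorphisms $K\to M$.

\begin{prop}\label{p:pencil}
Let $f,h\in\Hom_A(K,M)$ and $K'=\Ker f$. Suppose that
\begin{enumerate}[\rm(a)]
\item $M/h(K')\in\cT_c(A)$, and
\item $M/\bigl(f(K)+h(K')\bigr)\in\cT_{c+1}(A)$.
\end{enumerate}
Then the cokernel of $h+tf:K_{F(t)}\to M_{F(t)}$ belongs to
$\cT_{c+1}(A_{F(t)})$.
\end{prop}

\begin{proof}
Let $C$ be the cokernel of $h+tf:K[t]\to M[t]$, let $C_0$ be the
image of $M$ in $C$, and put $C_1=C_0+C_0t$. In $C$ we have the
relations
\begin{equation}\label{e:relations}
h(a)+f(a)t=0 \qquad\text{for all } a\in K.
\end{equation}
Taking $a\in K'$ shows that $h(K')$ maps to zero in $C$. Hence
$C_0$ is a quotient of $M/h(K')$.

The map $M\to C_1/C_0$, $m\mapsto mt$, is surjective. It kills
$h(K')$ by what was just said, and it kills $f(K)$ by
\eqref{e:relations}. Hence $C_1/C_0$ is a quotient of
$M/(f(K)+h(K'))$. Now apply Proposition \ref{p:gain}.
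\end{proof}

\subsection{}
The global dimension of $A_{F(t)}$ can be larger than that of $A$.
So a large grade does not force the generic cokernel to vanish,
and we have to return to $A$. Only the grade is tracked in this
step; nothing is claimed about subquotients.

\begin{prop}\label{p:special}
Let $g:K[t]\to M[t]$ be a homomorphism of $A[t]$-modules whose
cokernel $C$ satisfies
\[
j_{A_{F(t)}}\bigl(C\otimes_{F[t]}F(t)\bigr)\geq c.
\]
For $\lambda\in F$, let $g_\lambda:K\to M$ be obtained from $g$ by
setting $t=\lambda$. Then $j_A(\Coker g_\lambda)\geq c$ for all
but finitely many $\lambda\in F$.
\end{prop}

\begin{proof}
Put $E^i=\Ext^i_{A[t]}(C,A[t])$. These are finitely generated left
$A[t]$-modules. For $i<c$ we have $E^i\otimes_{F[t]}F(t)=0$, so
$E^i$ is killed by a nonzero polynomial in $F[t]$.

In any left or right $A[t]$-module, the kernels of the operators
$t-\lambda$ for distinct $\lambda\in F$ are submodules whose sum
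is direct. If the module is Noetherian, only finitely many of them
are nonzero. Therefore, for all but finitely many $\lambda$, the
operator $t-\lambda$ is injective on $C$ and on $E^c$, and
bijective on $E^i$ for $i<c$. Fix such a $\lambda$, and regard $A$
as $A[t]/(t-\lambda)$.

\medbreak

Since $t-\lambda$ is injective on $C$, a free resolution of $C$
reduces modulo $t-\lambda$ to a free resolution of
$C/C(t-\lambda)=\Coker g_\lambda$. Thus
\[
\Ext^i_A(\Coker g_\lambda,A)\cong\Ext^i_{A[t]}(C,A).
\]
The right hand side lies in an exact sequence
\[
E^i\xrightarrow{\,t-\lambda\,}E^i\longrightarrow
\Ext^i_{A[t]}(C,A)\longrightarrow
E^{i+1}\xrightarrow{\,t-\lambda\,}E^{i+1},
\]
and so it vanishes for $i<c$.
\end{proof}


\section{Surjections onto torsion modules}\label{s:torsion}

\subsection{}
Let $K$ be a right ideal of a ring $A$, let $M$ be an $A$-module,
and let $h\in\Hom_A(K,M)$. For $m\in M$ we define
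\[
h_m:K\longrightarrow M,\qquad h_m(a)=h(a)+ma.
\]
We keep the letter $h$ for the map obtained by extending scalars.
The aim of this section is to make $h_m$ surjective.

\medbreak

If $A$ is simple and $K\neq0$, then the two-sided ideal $AK$
equals $A$. Hence
\begin{equation}\label{e:MK}
MK=M \qquad\text{for every $A$-module } M.
\end{equation}

\begin{prop}\label{p:generic}
Let $A$ be a simple Noetherian ring with center $F$, let $K$ be a
nonzero right ideal, $M$ a torsion module, and $h\in\Hom_A(K,M)$.
For every $c\geq1$ there are a rational extension $L/F$ and an
element $m\in M_L$ such that
\[
\Coker\bigl(h_m:K_L\to M_L\bigr)\in\cT_c(A_L).
\]
\end{prop}

\begin{proof}
We use induction on $c$, for all $A,K,M,h$ at once. For $c=1$ take
$L=F$ and $m=0$. Assume that the statement holds for $c$, and fix
$A$. To prove it for $c+1$ we use Noetherian induction on $M$.
Thus we may assume that $M\neq0$, and that the statement for $c+1$
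holds for every proper quotient of $M$, with any nonzero right
ideal and any homomorphism.

\medbreak

By \eqref{e:MK} there is $x\in M$ with $xK\neq0$. Define $f:K\to
M$ by $f(a)=xa$, and put
\[
N=f(K)\neq0,\qquad K'=\Ker f.
\]
The right ideal $K'$ is nonzero by Lemma \ref{l:basic}(2). We
shall arrange the two hypotheses of Proposition \ref{p:pencil} in
turn. Each time we are free to replace $h$ by some $h_m$, and to
extend scalars to a rational extension. Extension of scalars is
exact, so it preserves the descriptions of $N$ and $K'$. By
Corollary \ref{c:basechange}, it also preserves membership in each
class $\cT_i$.

\medbreak

\noindent
{\em Step 1.} Apply the Noetherian induction hypothesis to the
proper quotient $M/N$, the right ideal $K'$, and the map $K'\to
M/N$ induced by $h$. Lift the resulting element to an element
$m_1$ of the corresponding scalar extension of $M$. After
extending scalars and replacing $h$ by $h_{m_1}$, we have
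\begin{equation}\label{e:step1}
M/\bigl(N+h(K')\bigr)\in\cT_{c+1}.
\end{equation}
The Noetherian induction hypothesis is not used again.

\medbreak

\noindent
{\em Step 2.} Put
\[
K''=\{a\in K'\mid h(a)\in N\}.
\]
This is the kernel of a homomorphism from $K'$ to the torsion
module $M/N$, so it is a nonzero right ideal. Apply the statement
for $c$, over the ring obtained in Step 1, to the torsion module
$N$, the right ideal $K''$, and the restriction $h:K''\to N$.
After a further extension of scalars we obtain $m_2\in N$ such
that $N/h_{m_2}(K'')\in\cT_c$.

Since $m_2\in N$, we have $N+h_{m_2}(K')=N+h(K')$. So we may
replace $h$ by $h_{m_2}$ without disturbing \eqref{e:step1}. Now
consider the exact sequence
\[
0\longrightarrow N/\bigl(N\cap h(K')\bigr)\longrightarrow M/h(K')
\longrightarrow M/\bigl(N+h(K')\bigr)\longrightarrow0.
\]
The term on the left is a quotient of $N/h(K'')\in\cT_c$, and the
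term on the right lies in $\cT_{c+1}$. Therefore
\begin{equation}\label{e:step2}
M/h(K')\in\cT_c.
\end{equation}

\medbreak

\noindent
{\em Step 3.} By \eqref{e:step1} and \eqref{e:step2}, Proposition
\ref{p:pencil} applies to $f$ and $h$. After adjoining one more
variable $t$, the cokernel of $h+tf=h_{xt}$ lies in $\cT_{c+1}$.
In terms of the original $h$, the required element is
$m=m_1+m_2+xt$.
\end{proof}

\subsection{}
For a regular ring with infinite center, the auxiliary variables
can be removed.

\begin{thm}\label{t:torsion}
Let $R$ be a regular simple Noetherian ring with infinite center.
Let $K$ be a nonzero right ideal, $M$ a torsion module, and
$h\in\Hom_R(K,M)$. Then $h_m$ is surjective for some $m\in M$.
\end{thm}

\begin{proof}
Let $k$ be the center of $R$ and $d$ its global dimension. By
Proposition \ref{p:generic} with $c=d+1$, there are
$L=k(t_1,\dotsc,t_r)$ and $m\in M_L$ such that
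\begin{equation}\label{e:large}
j_{R_L}(\Coker h_m)\geq d+1.
\end{equation}
Choose $L$ and $m$ satisfying \eqref{e:large} with $r$ as small as
possible.

Suppose that $r>0$, and put $F=k(t_1,\dotsc,t_{r-1})$ and $t=t_r$.
Write $m=n(t)/\pi(t)$, where $n(t)\in M_F[t]$ and $0\neq\pi(t)\in
F[t]$. Define
\[
g:K_F[t]\longrightarrow M_F[t],\qquad g(a)=h(a)\pi(t)+n(t)a.
\]
Over $L$, this map has the same cokernel as $h_m$. The field $F$
is infinite, so Proposition \ref{p:special} provides $\lambda\in
F$ with $\pi(\lambda)\neq0$ and $j_{R_F}(\Coker g_\lambda)\geq
d+1$. But $g_\lambda=\pi(\lambda)h_{m'}$, where
$m'=n(\lambda)/\pi(\lambda)\in M_F$. This contradicts the
minimality of $r$.

Hence $r=0$, so that $m\in M$. By Lemma \ref{l:basic}(3),
\eqref{e:large} implies that $\Coker h_m=0$.
\end{proof}


\section{Projective modules over regular simple rings}\label{s:projective}

\subsection{}
Rank defines a homomorphism $\rho:K_0(R)\to\bZ$. The following
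theorem is proved in Section \ref{s:proof}.

\begin{thm}\label{t:main}
Let $R$ be a simple Noetherian ring of finite global dimension
whose center is infinite.
\begin{enumerate}[\rm(1)]
\item There is a projective $R$-module $U$ of rank $1$. The ring
$D=\End_R(U)$ is a domain, and $R$ is Morita equivalent to $D$.
\item If $P$ and $Q$ are projective and $\rho(P)>\rho(Q)$, then
$Q$ is isomorphic to a direct summand of $P$.
\item Every class $\xi\in K_0(R)$ with $\rho(\xi)\geq1$ is the
class of a projective module. If $\rho(\xi)\geq2$, this module is
unique up to isomorphism.
\end{enumerate}
\end{thm}

Part (1) answers the question of \S\ref{ss:history} for every ring
with infinite center.

\subsection{}
The theorem has the following consequences for the ring itself.

\begin{cor}\label{c:structure}
Let $R$ and $D$ be as in Theorem \ref{t:main}, and put
$n=\rho(R)$.
\begin{enumerate}[\rm(1)]
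\item There is a nonzero projective right ideal $I$ of $D$ such
that
\[
R\cong\End_D(D^{n-1}\oplus I).
\]
In particular, if $R$ has no idempotents other than $0$ and $1$,
then $R$ is a domain.
\item The ring $R$ is isomorphic to a full matrix ring over some
domain if and only if $[R]$ is divisible by $n$ in $K_0(R)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (2) of the theorem gives $R\cong U^{n-1}\oplus U'$, with $U'$
projective of rank $1$. As $R$ is simple, $U'$ is a generator, so
there is a nonzero map $U'\to U$. Comparing ranks shows that it is
injective. The equivalence $\Hom_R(U,-)$ therefore takes $U'$ to a
projective right ideal $I$ of $D$, which proves (1).

If $R\cong M_s(D')$ for a domain $D'$, then $D'$ is Noetherian and
$s=n$, and $R\cong(e_{11}R)^n$ as a module. Conversely, suppose
that $[R]=n\xi$. We may assume that $n\geq2$. Then $\rho(\xi)=1$,
and part (3) of the theorem gives a projective module $V$ with
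$[V]=\xi$ and $R\cong V^n$. Thus $R\cong M_n(\End_R(V))$. The ring
$\End_R(V)$ is a domain, because every nonzero endomorphism of $V$
is injective.
\end{proof}

\subsection{}
As an example, let $G\subset Sp_{2r}(\bC)$ be a finite group,
acting on the $r$-th Weyl algebra $W$, and let $\alpha$ be a
$2$-cocycle on $G$ with values in $\bC^\times$. The crossed
product $W*_\alpha G$ is simple and Noetherian of global dimension
$r$. If $\alpha$ is trivial, the averaging idempotent of $G$
generates a projective module of rank $1$. For general $\alpha$
that idempotent is not available, but Theorem \ref{t:main} shows
that $W*_\alpha G$ is still Morita equivalent to a domain.

\begin{rem}\label{r:gorenstein}
Regularity enters Theorem \ref{t:torsion}, and hence part (2) of
Theorem \ref{t:main}, only through Lemma \ref{l:basic}(3). The
conclusion of that lemma also holds if $R$ has injective dimension
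at most $d$ on both sides, by the biduality isomorphism $M\cong
\mathrm{R}\!\Hom(\mathrm{R}\!\Hom(M,R),R)$. So a simple Noetherian
ring with infinite center and finite injective dimension on both
sides is Morita equivalent to a domain if and only if
$\rho:K_0(R)\to\bZ$ is surjective.
\end{rem}


\section{Proof of the main theorem}\label{s:proof}

\subsection{}
Throughout this section $R$ is as in Theorem \ref{t:main}. We
begin by extending Theorem \ref{t:torsion} to modules of arbitrary
rank. The three parts of the main theorem are then deduced in
\S\S\ref{ss:split}--\ref{ss:cancel}.

\medbreak

Let $P,Q$ be modules and $N\subseteq Q$ a submodule. For $n\in N$
and $\alpha\in P^*$, we write $n\alpha$ for the map $p\mapsto
n\cdot\alpha(p)$. Let $NP^*\subseteq\Hom_R(P,Q)$ denote the group
of finite sums of such maps.

\begin{prop}\label{p:onto}
Let $P$ be torsion-free and $\rho(P)>\rho(Q)$. Let $N\subseteq Q$
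be a submodule and $\phi:P\to Q$ a homomorphism with
$\phi(P)+N=Q$. Then $\phi+\psi$ is surjective for some $\psi\in
NP^*$.
\end{prop}

\begin{proof}
Adding an element of $NP^*$ to $\phi$ does not change $\phi(P)+N$.
We use induction on $\rho(Q)$.

\medbreak

Suppose first that $Q$ is torsion. Then $P_0=\phi^{-1}(N)$ is
nonzero, because $P/P_0$ is torsion and $P$ is not. Since $P$
embeds in a free module, there is $\alpha\in P^*$ with
$\alpha(P_0)\neq0$. The module $\alpha(P_0)$ is not torsion, so
$P_0\cap\Ker\alpha$ is not essential in $P_0$. Choose a nonzero
submodule $P'\subseteq P_0$ on which $\alpha$ is injective.

Apply Theorem \ref{t:torsion} to the right ideal $K=\alpha(P')$
and the map
\[
h:K\longrightarrow N,\qquad h(\alpha(p))=\phi(p)\quad(p\in P').
\]
We obtain $m\in N$ such that $(\phi+m\alpha)(P')=N$. The image of
$\phi+m\alpha$ thus contains $N$, and together with $N$ it spans
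$Q$. So it equals $Q$.

\medbreak

Now let $\rho(Q)>0$. We may assume that $\phi(P)$ is not torsion.
Indeed, if it is torsion, then $N$ is not. Take $0\neq\alpha\in
P^*$. By \eqref{e:MK} we have $N\alpha(P)=N$, so $n\alpha(P)$ is
not torsion for some $n\in N$. We then replace $\phi$ by
$\phi+n\alpha$.

The module $P$ has an essential submodule which is a direct sum of
uniform submodules. At least one of the summands, say $V$, has
non-torsion image under $\phi$. Let $P_1$ be the preimage in $P$
of the torsion submodule of $P/V$. Then $P/P_1$ is torsion-free,
and $\rho(P_1)=\rho(\phi(P_1))=1$. The induction hypothesis
applies to the map
\[
\overline\phi:P/P_1\longrightarrow Q/\phi(P_1)
\]
and the image $\overline N$ of $N$ in $Q/\phi(P_1)$. It gives
$\overline\psi\in\overline N(P/P_1)^*$ such that
$\overline\phi+\overline\psi$ is surjective. Lift $\overline\psi$
to an element $\psi\in NP^*$ that vanishes on $P_1$. The image of
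$\phi+\psi$ contains $\phi(P_1)$ and maps onto $Q/\phi(P_1)$, so
it equals $Q$.
\end{proof}

\subsection{}\label{ss:split}
Let $P,Q$ be projective with $\rho(P)>\rho(Q)$. Proposition
\ref{p:onto}, with $N=Q$ and $\phi=0$, gives a surjection $P\to
Q$. It splits, which proves part (2) of Theorem \ref{t:main}. Its
kernel is a projective module of class $[P]-[Q]$. Every element of
$K_0(R)$ is such a difference, so the first assertion of part (3)
follows as well.

\subsection{}\label{ss:rank-one}
Let $V$ be a uniform right ideal of $R$. As $R$ is regular, $V$
has a finite resolution by projective modules $P_i$. The class
$\sum_i(-1)^i[P_i]$ has rank $\rho(V)=1$. By \S\ref{ss:split}, it
is the class of a projective module $U$.

The trace ideal of $U$ is nonzero, hence equal to $R$. So $U$ is a
progenerator, and $R$ is Morita equivalent to $D=\End_R(U)$. The
image of a nonzero endomorphism of $U$ has rank $1$. Its kernel is
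then torsion-free of rank $0$, and so it is zero. Therefore $D$ is
a domain, which proves part (1).

\subsection{}\label{ss:cancel}
It remains to prove uniqueness in part (3). Let $P,P'$ be
projective with $[P]=[P']$ and $\rho(P)\geq2$. Since $U$ is a
progenerator, $P\oplus U^s\cong P'\oplus U^s$ for some $s$.
Cancelling one copy of $U$ at a time, we may assume that $s=1$.
There is then a surjection
\[
(\phi,a):P\oplus U\longrightarrow U
\]
with kernel isomorphic to $P'$.

Apply Proposition \ref{p:onto} with $Q=U$ and $N=a(U)$; this is
possible because $\rho(P)>1$. Every element of $NP^*$ factors
through $a$, so there is $\tau:P\to U$ such that
$\phi'=\phi+a\tau$ is surjective. As $U$ is projective, there is
$\sigma:U\to P$ with $\phi'\sigma=1-a$. Precomposing $(\phi,a)$
with the automorphism $(p,u)\mapsto(p,u+\tau p)$ of $P\oplus U$
gives $(\phi',a)$. Precomposing further with
$(p,u)\mapsto(p+\sigma u,u)$ gives $(\phi',1)$. The kernel of the
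last map is $\{(p,-\phi'p)\mid p\in P\}\cong P$. Hence $P'\cong
P$, and Theorem \ref{t:main} is proved. \qed


\end{document}
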